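\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\Stab}{\mathrm{Stab}}

\title{Measure equivalence of finitely generated groups\\ is complete analytic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Borel complexity of classifying finitely generated groups up to measure equivalence: every analytic equivalence relation is Borel reducible to it. The same holds for orbit equivalence, and torsion-free groups on six generators suffice. In particular, there is a finitely generated group whose measure equivalence class is not Borel.

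The groups are obtained from Higman's pentagon of Baumslag--Solitar groups by enlarging one vertex group. The method of Horbez and Huang, which recovers such a pentagon from an intersection pattern of subrelations, shows that five of the generators are rigid. The sixth can be twisted by a non-integrable function, and the tail of this function encodes a witness for the analytic relation.
\end{abstract}

\section{Introduction}

\subsection{Context and statement of the main theorem}

In 1993, Gromov \cite{Gro} proposed to compare countable groups through their measure-preserving actions. Two groups are \emph{measure equivalent} if they have commuting, free, measure-preserving actions on a nonzero standard measure space, each with a fundamental domain of finite measure. They are \emph{orbit equivalent} if they have free probability measure-preserving (p.m.p.) actions with the same orbits. The second relation implies the first. The resulting classification has been carried out for many families, including amenable groups \cite{OW}, higher-rank lattices \cite{Fur1}, mapping class groups \cite{Kid1}, Higman groups on at least five generators \cite{HH}, and Baumslag--Solitar groups \cite{GPTTW}.

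This paper concerns the difficulty of the problem for all finitely generated groups. These form a Polish space $\calg$, whose points are the normal subgroups of the free groups $F_n$. An equivalence relation $E$ on a standard Borel space is \emph{Borel reducible} to another one, $E'$, if there is a Borel map $f$ such that $\xi E\eta\Leftrightarrow f(\xi)E'f(\eta)$. An analytic equivalence relation is \emph{complete} if every analytic equivalence relation is Borel reducible to it. Examples are bi-embeddability of countable graphs \cite{LR} and isomorphism of separable Banach spaces \cite{FLR}.

The algebraic and geometric relations on $\calg$ are far from complete. Isomorphism is a universal countable Borel equivalence relation, by a theorem of Thomas and Velickovic \cite{TV}. Virtual isomorphism and quasi-isometry, studied by Thomas \cite{Tho}, are also Borel. For measure equivalence, the definition only shows that the relation is analytic (Appendix~\ref{app}). The best lower bound known to us is due to Ioana and Tucker-Drob \cite{IT}. Answering a question of Thomas, they showed that measure equivalence on $\calg$ is not smooth, and that it lies above every countable Borel equivalence relation. This leaves open whether it is Borel, and even whether it is more complicated than isomorphism. We find its exact complexity.

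\begin{theo}\label{theo:main}
Let $E$ be an analytic equivalence relation on a standard Borel space. There is a Borel map $\xi\mapsto G(\xi)$ into the torsion-free groups on six generators such that:
\begin{enumerate}
\item if $\xi E\eta$, then $G(\xi)$ and $G(\eta)$ are orbit equivalent;
\item if $G(\xi)$ and $G(\eta)$ are measure equivalent, then $\xi E\eta$.
\end{enumerate}
Thus measure equivalence and orbit equivalence of finitely generated groups are complete analytic equivalence relations.
\end{theo}

It is known that orbit equivalence of the \emph{actions} of a fixed nonamenable group is not Borel \cite{GL}. That is a different problem: in Theorem~\ref{theo:main} only the groups are given, and all their actions have to be taken into account.

\paragraph{Questions.} Our groups are given by infinite presentations and do not have property~(T). Is measure equivalence of finitely presented groups $\Sigma^1_1$-complete as a decision problem? Is measure equivalence Borel on the set of groups with property~(T)?

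\subsection{Some consequences}

Already a single measure equivalence class can be as complicated as possible.

\begin{cor}\label{cor:class}
There is a finitely generated group $G_0$ such that every analytic subset of $2^\N$ is the preimage of the measure equivalence class of $G_0$ under some Borel map $2^\N\to\calg$. In particular, this class is not Borel.
\end{cor}

The group $G_0$ is constructed explicitly in Section~\ref{sec:groups}. The next corollary rules out the usual kinds of complete invariants, such as countable structures up to isomorphism or unitary operators up to conjugacy.

\begin{cor}\label{cor:invariants}
Neither measure equivalence nor orbit equivalence on $\calg$ is Borel reducible to the orbit relation of a Borel action of a Polish group. Both lie strictly above quasi-isometry for Borel reducibility.
\end{cor}

\subsection{Proof ingredients}

Let $I$ be the countable set of pairs $z=(M,e)$, where $e\in\N$ and $M=(M_1,\dots,M_n)$ is a finite sequence in $\{1,2,4,8,\dots\}$ with $n\ge1$ and $M_1=1$. We write $n(z)=n$ and $M_i(z)=M_i$. A function $\delta\in\Z^I$ is \emph{moderate} if there is a sequence $(\alpha_i)_{i\ge1}$ of positive integers, called a \emph{witness}, such that
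\[
|\delta(z)|\le\max_{1\le i\le n(z)}\frac{\alpha_i}{M_i(z)}\qquad\text{for every }z\in I.
\]
Moderate functions form a subgroup of $\Z^I$. We show in Proposition~\ref{prop:complete} that every analytic equivalence relation reduces to its coset relation. Theorem~\ref{theo:main} then follows from the classification of one family of groups.

\begin{theo}\label{theo:family}
There is a Borel family $(G_\varphi)_{\varphi\in\Z^I}$ of torsion-free groups on six generators such that, for all $\varphi,\psi\in\Z^I$, the following are equivalent.
\begin{enumerate}
\item The function $\psi-\varphi$ is moderate.
\item The groups $G_\varphi$ and $G_\psi$ are orbit equivalent.
\item The groups $G_\varphi$ and $G_\psi$ are measure equivalent.
\end{enumerate}
\end{theo}

\subsubsection{Five rigid generators}

Horbez and Huang \cite{HH} prove the rigidity of the Higman groups in two steps. They first recognize the vertex groups of Higman's polygon inside an orbit relation, using the way in which subrelations intersect. They then use the fact that the vertex groups interlock: the flexible direction of each one is the rigid direction of the next.

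Our starting point is that both steps survive when one vertex group is made much larger than the subgroup generated by its two edge groups. The group $G_\varphi$ has five generators $a_0,\dots,a_4$ attached to the sides of a pentagon, and a sixth generator $t$ in the enlarged vertex group. Every measure equivalence between $G_\varphi$ and $G_\psi$ yields a cocycle $c$ with
\begin{equation}\label{eq:shape}
c(a_k,\omega)=a_k\quad(k\in\Z/5\Z),\qquad c(t,\omega)=t\,b^{\beta(\omega)},
\end{equation}
where $b=a_1^3$ and $\beta$ takes values in $\Z[1/2]$. All the remaining freedom lies in one function $\beta$.

\subsubsection{One flexible generator}

For each $z\in I$, a relation of $G_\varphi$ forces a weighted alternating sum of translates of $\beta$ to be constant, equal to $\psi(z)-\varphi(z)$. If $\beta$ is integrable, this constant is $0$. In general it is bounded in terms of the quantiles of $\beta$, which give a witness for $\psi-\varphi$.

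Conversely, every witness can be realized by a suitable $\beta$. Here we use the fact, going back to Simons \cite{Sim} (see also \cite{PRWW}), that an alternating sum of identically distributed, non-integrable random variables can be a nonzero constant. The general principle of producing orbit equivalences by measurably trivializing an extension class is known; see \cite{Kid2}, and \cite{DT} for the role of integrability.

\paragraph{Structure of the paper.} Section~\ref{sec:dst} contains the descriptive set theory. The groups are constructed in Section~\ref{sec:groups}. Sections~\ref{sec:comb} and~\ref{sec:me} adapt the two steps of \cite{HH} and prove the implication $(3)\Rightarrow(1)$ of Theorem~\ref{theo:family}. Section~\ref{sec:oe} proves $(1)\Rightarrow(2)$ and deduces the statements above.

\section{A complete analytic coset relation}\label{sec:dst}

Complete analytic relations defined by the existence of a dominating sequence appear in \cite{Ros,FLR}. We need the following variant, and we prove it directly.

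\begin{prop}\label{prop:complete}
For every analytic equivalence relation $E$ on a standard Borel space, there is a Borel map $\xi\mapsto\varphi_\xi\in\Z^I$ such that $\xi E\eta$ if and only if $\varphi_\xi-\varphi_\eta$ is moderate.
\end{prop}

\begin{proof}
Embed the space as a Borel subset of $K=2^\N$, and extend $E$ by equality. Let $\mathcal N$ be the Baire space of sequences $(\alpha_i)_{i\ge2}$ of positive integers. Choose a continuous map $\pi:\mathcal N\to K^2$ with image $E$.

Let the coordinate $e\in\N$ enumerate the pairs $(U,N)$, where $U\subseteq K$ is a nonempty clopen set and $N\ge1$ is an integer. For $z=(M,U,N)\in I$, put
\[
D_z=\{\alpha\in\mathcal N:\ \alpha_i\le NM_i\text{ for }2\le i\le n(z)\}.
\]
Let $R_z\subseteq K^2$ be the union of $\overline{\pi(D_z)}$, its flip, and the diagonal. Define $\varphi_\xi(z)$ to be the minimum of $N$ and the distance from $\xi$ to $U$ in the graph $R_z$. As $R_z$ is compact, the sublevel sets of $\xi\mapsto\varphi_\xi(z)$ are compact. So $\xi\mapsto\varphi_\xi$ is Borel.

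Suppose that $(\xi,\eta)=\pi(\alpha)$, and set $\alpha_1=1$. Let $z=(M,U,N)$. If $\alpha\in D_z$, then $|\varphi_\xi(z)-\varphi_\eta(z)|\le1=\alpha_1/M_1$. Otherwise there is $i\le n(z)$ such that $|\varphi_\xi(z)-\varphi_\eta(z)|\le N<\alpha_i/M_i$. Thus $\varphi_\xi-\varphi_\eta$ is moderate.

Conversely, suppose that $\varphi_\xi-\varphi_\eta$ has a witness $\alpha$. Take $N=\alpha_1+1$ and $M_1=1$, and choose powers of two $M_i\ge\alpha_i$ for $i\ge2$. Let $U_n$ be the cylinder of length $n$ containing $\eta$, and let $z_n=((M_1,\dots,M_n),U_n,N)$. Then $\varphi_\eta(z_n)=0$, so $\varphi_\xi(z_n)\le\alpha_1<N$. Hence there is an $R_{z_n}$-path of length $N$ from $\xi$ to a point of $U_n$. The compact sets $R_{z_n}$ decrease. Passing to a subsequence, we get a path from $\xi$ to $\eta$ in $\bigcap_nR_{z_n}$.

It remains to see that $\bigcap_nR_{z_n}\subseteq E$. A point of $\bigcap_n\overline{\pi(D_{z_n})}$ is a limit of points $\pi(\gamma^n)$ with $\gamma^n\in D_{z_n}$. Each coordinate of $\gamma^n$ is bounded in $n$, so a subsequence converges in $\mathcal N$. The point therefore belongs to $\pi(\mathcal N)=E$. Since $E$ is symmetric and reflexive, the inclusion follows, and $\xi E\eta$ by transitivity.
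\end{proof}

\section{Higman pentagons with an enlarged vertex group}\label{sec:groups}

In this section, we construct the groups $G_\varphi$ and describe their actions on pentagonal complexes.

\subsection{Weighted words}

For $z\in I$, form a list $\lambda_{z,1},\dots,\lambda_{z,L(z)}$ of $n(z)$ consecutive \emph{blocks}, where the $i$-th block consists of $2^{i+2}$ copies of $1/M_i(z)$. In particular $\lambda_{z,1}=1$. Let $F$ be the free group on a letter $t$ and the set
\[
S=\{x_1,x_2\}\cup\{s_{z,j}:z\in I,\ 1\le j<L(z)\}.
\]
Put
\[
W_z=t\,s_{z,1}\,t^{-1}s_{z,2}\,t\,s_{z,3}\,t^{-1}\cdots s_{z,L(z)-1}\,t^{-1}.
\]
The $j$-th occurrence of $t$ in $W_z$ has exponent $(-1)^{j+1}$. Define a homomorphism $\chi$ from $F$ to the multiplicative group $\{2^m:m\in\Z\}$ by
\[
\chi(t)=\chi(x_1)=\chi(x_2)=1,\qquad \chi(s_{z,j})=\lambda_{z,j+1}/\lambda_{z,j}.
\]
Then $\chi$ takes the value $\lambda_{z,j}$ on the prefix of $W_z$ preceding the $j$-th occurrence of $t$.

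Let $C$ be the free group on $S\cup\{y_1,y_2\}\cup\{r_z:z\in I\}$.

\begin{lemma}\label{lemma:free}
The homomorphism $C\to F$ that fixes $S$, sends $y_i$ to $tx_it^{-1}$, and sends $r_z$ to $W_z$, is injective.
\end{lemma}

\begin{proof}
Each of $tx_it^{-1}$ and $W_z$ has the form $twt^{-1}$, where $w$ starts and ends with positive letters of $S$. Different words $w$ involve disjoint subsets of $S$. So in the image of a reduced word of $C$, the only cancellations are of single pairs $t^{-1}t$ between two consecutive factors of this form. No letter of $S$ cancels.
\end{proof}

We also write $\chi$ for the pullback of $\chi$ to $C$. Let $P=\langle\sigma\rangle*\langle\iota\mid\iota^3\rangle$, and define $\chi$ on $P$ by $\chi(\sigma)=2$ and $\chi(\iota)=1$.

\begin{lemma}\label{lemma:malnormal}
There is a $\chi$-preserving embedding of $C$ in $P$ whose image is malnormal and meets every conjugate of $\langle\sigma\rangle$ trivially.
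\end{lemma}

\begin{proof}
Enumerate the basis of $C$ as $c_1,c_2,\dots$, and write $\chi(c_j)=2^{e_j}$. Choose positive integers $l_1,m_1,n_1,l_2,m_2,n_2,\dots$, each at least ten times the previous one, with $l_j\ge10|e_j|$. Send $c_j$ to
\[
\sigma^{l_j}\,\iota\,\sigma^{m_j}\,\iota\,\sigma^{e_j-l_j-m_j-n_j}\,\iota\,\sigma^{n_j}.
\]
Substitute these words in a reduced word of $C$, and merge adjacent powers of $\sigma$. At the junctions, the exponents are $\pm(n_j+l_k)$, or else $n_j-n_k$ or $l_j-l_k$ with $j\ne k$. So apart from the syllables $\sigma^{\pm m_j}$, every exponent has absolute value within a factor $2$ of some $l_k$ or $n_k$. In particular it is nonzero, and different from every $\pm m_j$.

Hence $C$ embeds, and its nontrivial elements are hyperbolic in the Bass--Serre tree of $P$. Identify the edges of this tree with the elements of $P$. The axis of a nontrivial element of $C$ contains two consecutive edges $g,g\sigma^{m_j}$ for some $j$. Moreover, every such pair on such an axis satisfies $g\in C\sigma^{l_j}\iota$. If $p\in P$ conjugates a nontrivial element of $C$ into $C$, it sends one such pair to another. Then $g$ and $pg$ both lie in $C\sigma^{l_j}\iota$, so $p\in C$.
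\end{proof}

\subsection{The enlarged vertex group}

In the group $\mathbb Q\rtimes_\chi P$, put
\[
a_0=(0,\sigma),\qquad a_1=(1/3,\iota),\qquad b^q=(q,1)\quad(q\in\Z[1/2]).
\]
Let $B=\langle a_0,a_1\rangle$ and $A=\{b^q:q\in\Z[1/2]\}$. We have $b=a_1^3$ and $a_0ba_0^{-1}=b^2$. The kernel of $B\to P$ is the normal closure of $a_1^3$, which is $A$. A torsion element of $B$ is conjugate into $\langle A,a_1\rangle$, and the first coordinate embeds this subgroup in $\mathbb Q$. So $B$ is torsion-free.

Since $C$ is free, the embedding of Lemma~\ref{lemma:malnormal} lifts to $B$. Fix a lift, and thereby view $A\rtimes_\chi C$ as a subgroup of $B$. Given $\varphi\in\Z^I$, map $A\rtimes_\chi C$ to $A\rtimes_\chi F$ by the identity on $A$ and on $S$, and by
\[
y_i\mapsto tx_it^{-1},\qquad r_z\mapsto b^{\varphi(z)}W_z.
\]
This homomorphism is injective by Lemma~\ref{lemma:free}. Define
\[
\Lambda_\varphi=B*_{A\rtimes C}(A\rtimes F).
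\]
Thus $\Lambda_\varphi$ is obtained from $B$ by adding the generator $t$ and the relations
\begin{equation}\label{eq:relations}
tb^q=b^qt\ \ (q\in\Z[1/2]),\qquad tx_i=y_it\ \ (i=1,2),\qquad r_z=b^{\varphi(z)}W_z\ \ (z\in I).
\end{equation}
The homomorphism $\chi$ extends to $\Lambda_\varphi$, and $gb^qg^{-1}=b^{\chi(g)q}$ for all $g\in\Lambda_\varphi$. The quotient $\Lambda_\varphi/A$ is $P*_CF$.

\begin{lemma}\label{lemma:vertex}
The group $\Lambda_\varphi$ is torsion-free and nonamenable, and has the following properties.
\begin{enumerate}
\item The subgroup $\langle a_1\rangle$ is commensurated.
\item The subgroup $\langle a_0\rangle$ is malnormal, and meets every conjugate of $\langle a_1\rangle$ trivially.
\item An element commuting with a nontrivial power of $x_1$ and with a nontrivial power of $x_2$ belongs to $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group is an amalgam of torsion-free groups, and it contains $F$. The subgroup $\langle b\rangle$ is commensurated and has index $3$ in $\langle a_1\rangle$, which gives~(1).

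Let $T$ be the Bass--Serre tree of $P*_CF$. By Lemma~\ref{lemma:malnormal}, a nontrivial power of $\sigma$ fixes only the vertex $P$ of $T$. As $\langle\sigma\rangle$ is malnormal in $P$, it is malnormal in $P*_CF$. Suppose that $ga_0^mg^{-1}=a_0^n$ with $m\ne0$. Then $g=b^qa_0^l$ for some $q,l$, and $m=n$ by applying $\chi$. So $b^q$ commutes with $a_0^m$, which forces $q=0$. The rest of~(2) holds because $\chi(a_0)=2$ and $\chi(a_1)=1$.

Since $C$ is malnormal in $P$, no nontrivial element fixes two vertices of $T$ in the orbit of the vertex $F$. So $F$ is malnormal in $P*_CF$. The image of an element as in~(3) therefore lies in $F$. There it lies in $\langle x_1\rangle\cap\langle x_2\rangle=\{1\}$.
\end{proof}

\subsection{The pentagon and its developed complex}

Define
\[
G_\varphi=\langle\Lambda_\varphi,a_2,a_3,a_4\mid a_ka_{k+1}a_k^{-1}=a_{k+1}^2\text{ for }k=1,2,3,4\rangle,
\]
with indices in $\Z/5\Z$. It is generated by $a_0,\dots,a_4,t$. Its defining relations are~\eqref{eq:relations}, together with relations among the $a_k$ that do not depend on $\varphi$. A word that is trivial in $G_\varphi$ follows from finitely many relations, so it stays trivial for all parameters near $\varphi$. Hence the map $\varphi\mapsto G_\varphi\in\calg$ is Borel.

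Let $V_0=\Lambda_\varphi$. For $1\le k\le4$, let $V_k=\langle a_k,a_{k+1}\mid a_ka_{k+1}a_k^{-1}=a_{k+1}^2\rangle\cong\Z[1/2]\rtimes\Z$. Assertions~(1) and~(2) of Lemma~\ref{lemma:vertex} hold in every $V_k$, with $(a_k,a_{k+1})$ in place of $(a_0,a_1)$.

The group $G_\varphi$ is the direct limit of a pentagon of groups with vertex groups $V_k$, edge groups $\langle a_k\rangle$, and trivial face group. Give the pentagon the regular right-angled hyperbolic metric. Since $\langle a_k\rangle\cap\langle a_{k+1}\rangle=\{1\}$, the vertex links of the local developments are simple bipartite graphs. Their edges have length $\pi/2$, so their cycles have length at least $2\pi$. By \cite[Theorem~II.12.28]{BH}, the groups $V_k$ embed in $G_\varphi$, and $G_\varphi$ acts on a $\mathrm{CAT}(-1)$ complex $X_\varphi$ with the pentagon as a strict fundamental domain.

The vertices of $X_\varphi$ are the cosets $gV_k$, and we call $k$ the \emph{type} of $gV_k$. The edges are the cosets $g\langle a_k\rangle$, and the $2$-cells are the elements of $G_\varphi$. A torsion element would fix a point, hence a vertex. So $G_\varphi$ is torsion-free.

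Orient the edge $g\langle a_k\rangle$ from $gV_{k-1}$ to $gV_k$. Every vertex has infinitely many outgoing edges.

\begin{lemma}\label{lemma:fix}
Two distinct edges at a vertex have a nontrivial common stabilizer if and only if both are outgoing. If a nontrivial element fixes two points of $X_\varphi$, then the geodesic between them lies in an edge path of length at most $2$ fixed by this element.
\end{lemma}

\begin{proof}
At the vertex $V_k$, the incoming edges are the cosets of $\langle a_k\rangle$ in $V_k$, and the outgoing ones are the cosets of $\langle a_{k+1}\rangle$. The first claim thus follows from assertions~(1) and~(2) for $V_k$.

The fixed set of a nontrivial element is a convex subcomplex with no $2$-cell. It contains no reduced path of three edges, because the middle edge would be outgoing at both of its ends. This proves the second claim.
\end{proof}

\section{Combinatorial rigidity of five generators}\label{sec:comb}

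The \emph{intersection graph} $\Theta_\varphi$ has the same vertices as $X_\varphi$. Two distinct vertices are adjacent in $\Theta_\varphi$ when their common stabilizer is nontrivial. This section follows the argument of \cite[Section~4]{HH}. We give the details, since one of our vertex groups is not a Baumslag--Solitar group.

\begin{prop}\label{prop:comb}
Let $\theta:\Theta_\varphi\to\Theta_\psi$ be an isomorphism that sends vertices of type $0$ to vertices of type $0$. There is a unique bijection $f:G_\varphi\to G_\psi$ such that $\theta(gV_k)=f(g)V_k$ for all $g$ and $k$. It satisfies $f(ga_k)=f(g)a_k$ for all $g$ and $k$.
\end{prop}

\begin{lemma}\label{lemma:cycles}
The $1$-skeleton of $X_\varphi$ has no cycle of length less than $5$. Taking boundaries gives a bijection from the $2$-cells of $X_\varphi$ to the induced $5$-cycles of $\Theta_\varphi$.
\end{lemma}

\begin{proof}
Consider a nonconstant closed edge path without backtracking that is a concatenation of $m$ geodesics. Fill it with a reduced disk diagram. This diagram has $N\ge1$ cells, each of area $\pi/2$, and no vertex of valence one. Its curvature is at most $\pi/2$ at the $m$ corners. It is nonpositive at all other vertices: interior vertices have total angle at least $2\pi$, and the other boundary vertices have disconnected link or total angle at least $\pi$. The Gauss--Bonnet formula gives
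\[
2\pi+N\pi/2\le m\pi/2.
\]
So $m\ge5$, and if $m=5$ then the path is the boundary of one cell. In particular there are no cycles of length less than $5$.

Let $v_1,\dots,v_5$ be an induced cycle of $\Theta_\varphi$. The geodesics $[v_i,v_{i+1}]$ are edge paths, by Lemma~\ref{lemma:fix}. Suppose that $[v_{i-1},v_i]$ and $[v_i,v_{i+1}]$ share an edge. Their pointwise stabilizers are then nontrivial subgroups of the infinite cyclic stabilizer of that edge, so they intersect nontrivially. This makes $v_{i-1}$ and $v_{i+1}$ adjacent in $\Theta_\varphi$, a contradiction. So there is no backtracking, and the cycle bounds a $2$-cell.

Conversely, the geodesic between two nonconsecutive vertices of a $2$-cell crosses the interior of that cell. So these two vertices determine the cell, and they are not adjacent in $\Theta_\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comb}]
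By Lemma~\ref{lemma:cycles}, $\theta$ extends uniquely to a cellular isomorphism $X_\varphi\to X_\psi$. By Lemma~\ref{lemma:fix} and the absence of short cycles, an edge $vw$ is outgoing at $v$ if and only if $w$ is adjacent in $\Theta_\varphi$ to another $X_\varphi$-neighbour of $v$. So the isomorphism preserves the orientation of edges. The boundary of a $2$-cell is an oriented cycle with exactly one vertex of type $0$, so all types are preserved. The induced map on $2$-cells is the required bijection $f$.

Call the left cosets of $\langle a_k\rangle$ the \emph{$a_k$-lines}. Then $f$ sends $a_k$-lines onto $a_k$-lines. Fix $k\in\{1,2,3,4\}$. We claim that for $g'=ga_k^n$, we have $n\le0$ if and only if every $a_k$-line meeting $g\langle a_{k+1}\rangle$ also meets $g'\langle a_{k+1}\rangle$. Indeed, if $n\le0$, then
\[
ga_{k+1}^ma_k^n=g'a_{k+1}^{2^{-n}m}\qquad(m\in\Z).
\]
If $n>0$, the $a_k$-line through $ga_{k+1}$ misses $g'\langle a_{k+1}\rangle$, because $a_k^{-n}a_{k+1}a_k^n\notin\langle a_{k+1}\rangle$. The claim holds in $G_\psi$ as well, so $f$ preserves the order on $a_k$-lines. Hence $f(ga_k)=f(g)a_k$.

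It remains to treat $a_0$. The case $k=1$ gives $f(gb)=f(g)b$ for all $g$. Write $f(ga_0)=f(g)a_0^m$ and $f(gb^2a_0)=f(g)b^2a_0^n$. Since $a_0b=b^2a_0$, we get $a_0^mb=b^2a_0^n$. Applying $\chi$ gives $m=n$. Then $b^{2^m}=b^2$, so $m=1$.
\end{proof}

\section{From measure equivalence to moderate functions}\label{sec:me}

In this section, we prove the implication $(3)\Rightarrow(1)$ of Theorem~\ref{theo:family}. Cocycles are measurable and satisfy $c(gh,\omega)=c(g,h\omega)c(h,\omega)$. Identities between measurable objects are understood almost everywhere.

\subsection{Recognizing vertex stabilizers}

Let $G$ be a torsion-free countable group acting by cellular isometries, without inversion, on a connected $\mathrm{CAT}(-1)$ piecewise hyperbolic polyhedral complex $X$. Assume that $X$ has countably many cells, of finitely many shapes. We say that $(G,X)$ is \emph{admissible} if the following hypotheses of \cite[Theorem~5.1]{HH} hold.
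\begin{enumerate}
\item Every vertex stabilizer has an infinite, amenable, commensurated subgroup.
\item Every edge stabilizer is amenable, and has infinite index in the stabilizers of its endpoints.
\item Points that are sufficiently far apart have common stabilizers of uniformly bounded order.
\item If $\Stab(v)$ is amenable, then one of its infinite subgroups fixes either a vertex with nonamenable stabilizer, or two distinct vertices other than $v$.
\item There is a bound on the length of sequences $v_1,v_2,\dots$ of vertices such that each $\bigcap_{j\le i+1}\Stab(v_j)$ has infinite index in $\bigcap_{j\le i}\Stab(v_j)$.
\end{enumerate}

The pair $(G_\varphi,X_\varphi)$ is admissible. The first two conditions hold by construction. The third follows from Lemma~\ref{lemma:fix}, and so does the fourth, by using two outgoing edges at $v$. For the fifth, two distinct vertices have a cyclic common stabilizer, so the sequences have length at most $3$.

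Take a free p.m.p.\ action of $G$. Let $\calr$ be the restriction of its orbit relation to a set of positive measure, and let $\rho:\calr\to G$ be given by $\rho(g\omega,\omega)=g$. We use two standard facts, which hold for every subset $U$ of positive measure \cite[Appendix~B]{HH}.
\begin{itemize}
\item[(a)] If $H_1\le H_2$ has infinite index, then $\rho^{-1}(H_1)_{|U}\ne\rho^{-1}(H_2)_{|U}$.
\item[(b)] The relation $\rho^{-1}(H)_{|U}$ is amenable if and only if $H$ is amenable.
\end{itemize}
For a vertex $v$, put $\calr_v=\rho^{-1}(\Stab(v))$. A subrelation of $\calr$ is \emph{of vertex stabilizer type} for $\rho$ if there is a countable partition of a conull set such that, on each piece, it agrees with some $\calr_v$.

\begin{theo}[{Horbez--Huang \cite[Lemma~5.18]{HH}}]\label{theo:HH}
Let $(G,X)$ and $(G',X')$ be admissible. Suppose that $\calr$ arises as above both from $G$ and from $G'$, with cocycles $\rho$ and $\rho'$. Then a subrelation of $\calr$ is of vertex stabilizer type for $\rho$ if and only if it is of vertex stabilizer type for $\rho'$.
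\end{theo}

The cited lemma is stated for one admissible pair. It characterizes the subrelations of vertex stabilizer type by a maximality property and by their intersections with other subrelations. The characterizing condition does not mention $G$, $X$ or $\rho$. Applying the lemma to each of the two pairs therefore gives Theorem~\ref{theo:HH}.

\subsection{The shape of the cocycle}

\begin{prop}\label{prop:cocycle}
If $G_\varphi$ and $G_\psi$ are measure equivalent, then there are a p.m.p.\ action of $G_\varphi$ on a space $(\Omega,\mu)$, a measurable function $\beta:\Omega\to\Z[1/2]$, and a cocycle $c:G_\varphi\times\Omega\to G_\psi$ satisfying~\eqref{eq:shape}.
\end{prop}

\begin{proof}
By \cite{Fur2}, the groups have stably orbit equivalent free ergodic p.m.p.\ actions. Let $(\Omega,\mu)$ be the space on which $G_\varphi$ acts. Let $\calr$ be the common restricted orbit relation, on a subset $\Omega_0\subseteq\Omega$, with cocycles $\rho$ to $G_\varphi$ and $\rho'$ to $G_\psi$. For a vertex $v'$ of $X_\psi$, write $\calr'_{v'}=(\rho')^{-1}(\Stab(v'))$.

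\emph{Step 1: isomorphisms of intersection graphs.} We argue as in \cite[Lemma~5.19]{HH}. Let $v$ be a vertex of $X_\varphi$. By Theorem~\ref{theo:HH}, $\Omega_0$ is covered by countably many sets $U$ on which $(\calr_v)_{|U}=(\calr'_{v'})_{|U}$ for some $v'$. Put $\theta_\omega(v)=v'$ for $\omega\in U$. This is well defined by~(a), because the common stabilizer of two distinct vertices has infinite index in the stabilizer of each. Exchanging the two groups gives an inverse, so $\theta_\omega$ is a bijection between the vertex sets.

By~(a) and torsion-freeness, distinct vertices $v,w$ are adjacent in $\Theta_\varphi$ if and only if $(\calr_v\cap\calr_w)_{|U}$ is nontrivial, where $U$ is any set of positive measure. The same holds in $\Theta_\psi$. So $\theta_\omega$ is an isomorphism $\Theta_\varphi\to\Theta_\psi$. The vertices of type $0$ are those with nonamenable stabilizer, so $\theta_\omega$ preserves them by~(b).

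Suppose that $U$ and $gU$ lie in $\Omega_0$, and that $\rho'(g\omega,\omega)=g'$ on $U$. Then $(\calr_v)_{|U}=(\calr'_{v'})_{|U}$ implies $(\calr_{gv})_{|gU}=(\calr'_{g'v'})_{|gU}$. It follows that
\[
\theta_{g\omega}(gv)=\rho'(g\omega,\omega)\,\theta_\omega(v)\qquad(\omega,g\omega\in\Omega_0).
\]

\emph{Step 2: the cocycle.} Let $f_\omega$ be the bijection associated with $\theta_\omega$ by Proposition~\ref{prop:comb}. By uniqueness, $f_{g\omega}$ agrees with $h\mapsto f_\omega(g^{-1}h)$ up to left multiplication by an element of $G_\psi$. As $G_\varphi\Omega_0$ is conull, this rule defines $f_\omega$, up to left multiplication, for almost every $\omega\in\Omega$. The formula
\[
c(g,\omega)=f_\omega(g^{-1})^{-1}f_\omega(1)
\]
is unaffected by left multiplication, and defines a cocycle. Proposition~\ref{prop:comb} gives $c(a_k,\omega)=a_k$ and $c(t,\omega)\in\Lambda_\psi$. In particular $c(h,\omega)=h$ for all $h\in B$.

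\emph{Step 3: the generator $t$.} Write $c(t,\omega)=t\,d(\omega)$. The relation $tx_i=y_it$ holds in both groups, and $x_i,y_i\in B$. Hence
\[
t\,d(x_i\omega)\,x_i=y_i\,t\,d(\omega)=t\,x_i\,d(\omega),
\]
that is, $d(x_i\omega)=x_id(\omega)x_i^{-1}$. Apply Poincar\'e recurrence to the countably many level sets of $d$. It shows that $d(\omega)$ commutes with a nontrivial power of $x_1$ and with a nontrivial power of $x_2$. By Lemma~\ref{lemma:vertex}(3), $d(\omega)\in A$.
\end{proof}

\subsection{Extracting a witness}

We now evaluate a cocycle of the form~\eqref{eq:shape} on the word $W_z$. Each letter $s_{z,j}$ contributes itself. The other letters contribute
\[
c(t,\omega)=b^{\beta(\omega)}t\qquad\text{or}\qquad c(t^{-1},\omega)=b^{-\beta(t^{-1}\omega)}t^{-1},
\]
evaluated at the appropriate translate of $\omega$. Moving all powers of $b$ to the left gives
\begin{equation}\label{eq:sum}
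c(W_z,\omega)=b^{\Sigma_z(\omega)}W_z,\qquad
\Sigma_z(\omega)=\sum_{j=1}^{L(z)}(-1)^{j+1}\lambda_{z,j}\,\beta(g_{z,j}\omega).
\end{equation}
Here $g_{z,j}$ is the suffix of $W_z$ that follows the $j$-th occurrence of $t$ when $j$ is odd, and the suffix that begins with this occurrence when $j$ is even.

\begin{prop}\label{prop:necessary}
If $G_\varphi$ and $G_\psi$ are measure equivalent, then $\psi-\varphi$ is moderate.
\end{prop}

\begin{proof}
Let $c$ and $\beta$ be as in Proposition~\ref{prop:cocycle}. Applying $c$ to the relation $r_z=b^{\varphi(z)}W_z$ of $G_\varphi$ gives $r_z=b^{\varphi(z)+\Sigma_z(\omega)}W_z$ in $G_\psi$. Since $r_z=b^{\psi(z)}W_z$ in $G_\psi$, we get $\Sigma_z=\psi(z)-\varphi(z)$ almost everywhere.

Choose positive integers $\gamma_i$ such that $\mu(\{|\beta|>\gamma_i\})<2^{-2i-2}$. They do not depend on $z$. Now fix $z$. The action preserves $\mu$, and the $i$-th block has $2^{i+2}$ indices. So the set of $\omega$ such that $|\beta(g_{z,j}\omega)|>\gamma_i$ for some $j$ in the $i$-th block has measure less than $2^{-i}$. The complement of the union of these sets has positive measure. Evaluating $\Sigma_z$ there gives
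\[
|\psi(z)-\varphi(z)|\le\sum_{i\le n(z)}\frac{2^{i+2}\gamma_i}{M_i(z)}\le\max_{i\le n(z)}\frac{2^{2i+2}\gamma_i}{M_i(z)}.
\]
Thus $(2^{2i+2}\gamma_i)_{i\ge1}$ is a witness.
\end{proof}

\section{From moderate functions to orbit equivalence}\label{sec:oe}

In this section, we construct the function $\beta$ from a witness, and use it to twist the generator $t$.

\subsection{Constant alternating sums}

\begin{lemma}\label{lemma:sums}
Let $(\alpha_i)_{i\ge1}$ be positive integers. There is a measurable function $\beta:[0,1]\to\Z$ with the following property. For every $i\ge1$ and every integer $m$ with $|m|\le\alpha_i$, there are measure-preserving automorphisms $T_1,\dots,T_{2^{i+2}}$ of $[0,1]$ such that
\[
\sum_{j=1}^{2^{i+2}}(-1)^{j+1}\beta\circ T_j=m.
\]
\end{lemma}

\begin{proof}
We start with a known coupling of St.\ Petersburg variables (see \cite{Sim,PRWW}). Let $Z$ take the value $2^n$ with probability $2^{-n-1}$, for $n\ge0$. According to an independent fair coin, let $(Z',Z'')$ be $(2Z,1)$ or $(1,2Z)$. Then $Z'$ and $Z''$ have the same law as $Z$. The quadruples
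\[
(Z',Z,Z'',Z),\qquad(Z,Z',Z,Z''),\qquad(Z,Z,Z,Z)
\]
have alternating sums $1$, $-1$ and $0$ respectively. Let $\nu_i$ be the law of a sum of $\alpha_i$ independent copies of $Z$. Adding $\alpha_i$ independent quadruples of suitable kinds gives a random quadruple with marginals $\nu_i$ and alternating sum $m$.

Put $\nu=\sum_{i\ge1}2^{-i}\nu_i$, and choose $\beta$ with law $\nu$. Given $i$ and $m$, divide $2^{i+2}$ positions into $2^i$ consecutive quadruples, and select one of them uniformly at random. Fill it with an independent copy of the quadruple just constructed. Fill all other positions with the value of one further independent variable, of law $(\nu-2^{-i}\nu_i)/(1-2^{-i})$. The resulting variables $\beta_1,\dots,\beta_{2^{i+2}}$ all have law $\nu$, and their alternating sum is $m$.

Realize these variables on $[0,1]$. Corresponding level sets of $\beta_j$ and $\beta$ have equal measure. So $\beta_j=\beta\circ T_j$ for some measure-preserving automorphism $T_j$.
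\end{proof}

\subsection{Twisting the sixth generator}

\begin{prop}\label{prop:sufficient}
If $\psi-\varphi$ is moderate, then $G_\varphi$ and $G_\psi$ are orbit equivalent.
\end{prop}

\begin{proof}
Let $\delta=\psi-\varphi$, let $\alpha$ be a witness, and take $\beta$ from Lemma~\ref{lemma:sums}.

\emph{Step 1: an action of $G_\varphi$.} For $z\in I$, choose $i\le n(z)$ with $|M_i(z)\delta(z)|\le\alpha_i$. For the indices $j$ in the $i$-th block, let the $T_{z,j}$ be the automorphisms given by Lemma~\ref{lemma:sums} for $m=M_i(z)\delta(z)$. For all other indices, let $T_{z,j}$ be the identity. All blocks have even length, so
\begin{equation}\label{eq:delta}
\sum_{j=1}^{L(z)}(-1)^{j+1}\lambda_{z,j}\,\beta\circ T_{z,j}=\delta(z).
\end{equation}
Let $A\rtimes F$ act on $[0,1]$ as follows: $A$, $t$, $x_1$ and $x_2$ act trivially, and $s_{z,j}$ acts by $T_{z,j}T_{z,j+1}^{-1}$. This defines an action because $F$ is free. The suffix $g_{z,j}$ acts by $T_{z,j}T_{z,L(z)}^{-1}$. So by~\eqref{eq:delta}, the function $\Sigma_z$ of~\eqref{eq:sum} is constant, equal to $\delta(z)$.

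Co-induce this action from $A\rtimes F$ to $G_\varphi$, and take its product with a Bernoulli shift. We obtain a free p.m.p.\ action of $G_\varphi$ on a space $\Omega$, with an $(A\rtimes F)$-equivariant measure-preserving map $\Omega\to[0,1]$. Pull $\beta$ back to $\Omega$. It is invariant under $A$, $t$, $x_1$ and $x_2$, and we still have $\Sigma_z=\delta(z)$.

\emph{Step 2: a second action with the same orbits.} Let $\mathbb F$ be the free group on $a_0,\dots,a_4,t$. Let $N_\varphi$ and $N_\psi$ be the kernels of its maps onto $G_\varphi$ and $G_\psi$. Represent each element of $B$ by a fixed word in $a_0,a_1$, using $a_1^{3m}$ for $b^m$ when $m\in\Z$. Write $g\cdot\omega$ for the action of $\mathbb F$ through $G_\varphi$. Define a second action of $\mathbb F$ by
\[
a_k*\omega=a_k\cdot\omega,\qquad t*\omega=tb^{-\beta(\omega)}\cdot\omega.
\]
The last map preserves each level set of $\beta$, and agrees there with an element of $G_\varphi$. So it is a measure-preserving automorphism. Like $t$, it induces the identity on $[0,1]$.

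Let $\kappa,\kappa':\mathbb F\times\Omega\to\mathbb F$ be the cocycles, for the first and second action respectively, determined by
\[
\kappa(a_k,\omega)=\kappa'(a_k,\omega)=a_k,\qquad\kappa(t,\omega)=tb^{\beta(\omega)},\qquad\kappa'(t,\omega)=tb^{-\beta(\omega)}.
\]
The identities
\begin{equation}\label{eq:inverse}
g*\omega=\kappa'(g,\omega)\cdot\omega,\qquad g\cdot\omega=\kappa(g,\omega)*\omega,\qquad\kappa(\kappa'(g,\omega),\omega)=g
\end{equation}
hold on generators, because $\beta$ is $b$-invariant. The cocycle rule extends them to all $g\in\mathbb F$. In particular the two actions have the same orbits.

\emph{Step 3: the second action is a free action of $G_\psi$.} Apply $\kappa(\cdot,\omega)$ to the two sides of a defining relation of $G_\varphi$. We claim that the results are equal in $G_\psi$. This is clear for the relations among the $a_k$. For the first two families in~\eqref{eq:relations}, it holds because $\beta$ is invariant under $A$ and $x_i$, and these commute with $b$. For the third family, the computation~\eqref{eq:sum} turns the two sides into $r_z$ and $b^{\varphi(z)+\delta(z)}W_z$, which agree in $G_\psi$. Since $N_\varphi$ acts trivially in the first action, the cocycle rule now gives
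\[
\kappa(N_\varphi,\omega)\subseteq N_\psi.
\]

The letters $t$ and $s_{z,j}$ induce the same maps on $[0,1]$ in the two actions. So the same computation applies to $\kappa'$, with $-\beta$ in place of $\beta$. It shows that $\kappa'(\cdot,\omega)$ sends the two sides of each defining relation of $G_\psi$ to equal elements of $G_\varphi$. By the first identity in~\eqref{eq:inverse}, the second action factors through $G_\psi$.

Finally, suppose that $g*\omega=\omega$. Since $G_\varphi$ acts freely, $\kappa'(g,\omega)\in N_\varphi$. Hence $g=\kappa(\kappa'(g,\omega),\omega)\in N_\psi$. So the action of $G_\psi$ is free.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{theo:family} and~\ref{theo:main}]
Section~\ref{sec:groups} shows that the groups $G_\varphi$ are torsion-free, have six generators, and depend on $\varphi$ in a Borel way. In Theorem~\ref{theo:family}, the implication $(1)\Rightarrow(2)$ is Proposition~\ref{prop:sufficient}, the implication $(2)\Rightarrow(3)$ holds for all groups, and $(3)\Rightarrow(1)$ is Proposition~\ref{prop:necessary}. For Theorem~\ref{theo:main}, take $G(\xi)=G_{\varphi_\xi}$, with $\varphi_\xi$ given by Proposition~\ref{prop:complete}. Both relations are analytic by Appendix~\ref{app}.
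\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Let $G_0$ be the group associated with $\varphi=0$, and let $D\subseteq2^\N$ be analytic. If $D$ is empty, use the constant map to the trivial group. Otherwise, fix $\eta\in D$, and apply Proposition~\ref{prop:complete} to the relation whose classes are $D$ and the singletons outside $D$. By Theorem~\ref{theo:family}, $\xi\in D$ if and only if $G_{\varphi_\xi-\varphi_\eta}$ is measure equivalent to $G_0$. The same holds with orbit equivalence in place of measure equivalence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:invariants}]
By the previous proof, both relations have a non-Borel class. So neither reduces to a relation whose classes are all Borel. Orbits of Borel actions of Polish groups are Borel \cite[Theorem~15.14]{Kec}, and so are quasi-isometry classes. On the other hand, quasi-isometry reduces to both relations by Theorem~\ref{theo:main}.
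\end{proof}

\appendix
\section{Analyticity of the two relations}\label{app}

The finite groups form a countable subset of $\calg$, invariant under both relations. So it suffices to consider infinite groups. After taking a product with $[0,1]$, a coupling between infinite groups can be realized on $\mathbb R$ with Lebesgue measure. The measure-preserving automorphisms of $\mathbb R$ form a Polish group. It acts continuously on the Polish space of sets of finite measure, taken modulo null sets.

A coupling between two marked groups is specified by an automorphism for each generator, and by two sets $D,D'$ of finite positive measure, subject to the following conditions.
\begin{itemize}
\item Words that are trivial in the relevant group act trivially, and the two families of generators commute.
\item The translates of $D$ under the first group are pairwise disjoint and cover every bounded interval. The same holds for $D'$ and the second group.
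\end{itemize}
These conditions are Borel jointly in the groups and the data. By projecting, measure equivalence is analytic. Two groups are orbit equivalent exactly when they have a coupling with a common fundamental domain (see \cite{Fur2}). Adding the condition $D=D'$ shows that orbit equivalence is analytic too.

\end{document}
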